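\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\tri}{|\!|\!|}
\newcommand{\rd}{{\rm d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
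\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}

\begin{document}

\title{Derivation of the periodic two-dimensional nonlinear Schr\"odinger equation from many body quantum dynamics at every positive regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We derive the cubic nonlinear Schr\"odinger equation on the square torus from the dynamics of $N$ bosons, for condensed initial data that are bounded in $H^s$ for some $s>0$. The energy may be infinite. The interaction is either $N^{2\beta-1}V(N^\beta x)$, with any $\beta>0$ and no sign condition on $V$, or a repulsive radial potential in the Gross--Pitaevskii regime, hard discs included. We show that the theorem is false for $s=0$. The proof expands the Heisenberg field in operator valued Bourgain spaces, and uses the expansion to construct an almost conserved substitute for the number of excitations.
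\end{abstract}

\section{Introduction}

In a Bose--Einstein condensate nearly all particles occupy one orbital, and this orbital is expected to evolve by the cubic nonlinear Schr\"odinger equation. On a two-dimensional torus the equation is well posed far below the energy space, in $H^s$ for every $s>0$. Its published derivations from many body dynamics require finite energy. The purpose of this paper is to close this gap.

\medskip

Let $\Lambda=[-\pi,\pi]^{\times2}$ with periodic boundary conditions; other side lengths reduce to this one by scaling. On the space $L^2_{\rm sym}(\Lambda^N)$ of symmetric wave functions we consider the Hamiltonian
\begin{equation}\label{eq:ham}
H_N=\sum_{j=1}^N-\Delta_{x_j}+\sum_{i<j}^N W_N(x_i-x_j).
\end{equation}
We treat two classes of interactions, each with its coupling constant $b_0$.
\begin{itemize}
\item[(I)] $W_N(x)=N^{2\beta-1}V(N^\beta x)$, where $\beta>0$ and $V\in L^\infty(\bR^2)$ is real, even and compactly supported. Here $b_0=\int V$.
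\item[(II)] $W_N:\bR^2\to[0,\infty]$ is measurable, radial and supported in $|x|\le d_N$, where $\log d_N/\log N\to-\infty$. Its scattering length $\mathfrak a_N>0$ satisfies $4\pi N/|\log\mathfrak a_N|\to b_0<\infty$.
\end{itemize}
For bounded $W\ge0$, the scattering length $\mathfrak a$ is defined by the property that the regular radial solution of $-2\Delta f+Wf=0$ is a multiple of $\log(|x|/\mathfrak a)$ for large $|x|$. For unbounded $W$ it is the limit of the scattering lengths of $\min(W,n)$. In that case $H_N$ is defined by its quadratic form, and wave functions are taken in the closure of the form domain. Class (II) contains the Gross--Pitaevskii potentials $e^{2N}V(e^Nx)$ and hard discs of diameter $e^{-N}$, both with $b_0=4\pi$.

\medskip

For a normalized $\psi_N$ we put $\psi_{N,t}=e^{-itH_N}\psi_N$. We denote by $\gamma_N^{(k)}$ and $\gamma_{N,t}^{(k)}$ the $k$-particle marginals of $\psi_N$ and $\psi_{N,t}$, normalized to have trace one. The limiting equation is
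\begin{equation}\label{eq:nls}
i\partial_t\ph_t=-\Delta\ph_t+b_0|\ph_t|^2\ph_t,\qquad \ph_{t=0}=\ph .
\end{equation}
Bourgain \cite{B} proved that it is locally well posed in $H^s(\Lambda)$ for all $s>0$. We write $[0,T_*)$ for the lifespan of his solution. Herr and Kwak \cite{HK} proved that $T_*=\infty$ whenever $b_0\ge0$. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $W_N$ belong to class {\rm(I)} or {\rm(II)}, and let $s>0$. Suppose that the normalized wave functions $\psi_N\in L^2_{\rm sym}(\Lambda^N)$ have the following two properties.
\begin{itemize}
\item The $H^s$ norm per particle is bounded:
\begin{equation}\label{eq:reg}
\sup_N\ \tr\,(1-\Delta)^s\gamma_N^{(1)}<\infty .
\end{equation}
\item There is $\ph\in L^2(\Lambda)$ such that
\begin{equation}\label{eq:fact}
\tr\,\big|\gamma_N^{(1)}-|\ph\rangle\langle\ph|\big|\to0\qquad\text{as }N\to\infty .
\end{equation}
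\end{itemize}
Then $\ph\in H^s(\Lambda)$ and, for all $k\ge1$ and $T<T_*$,
\begin{equation}\label{eq:claim}
\sup_{0\le t\le T}\tr\,\big|\gamma_{N,t}^{(k)}-|\ph_t\rangle\langle\ph_t|^{\otimes k}\big|\to0\qquad\text{as }N\to\infty .
\end{equation}
In particular, if $b_0\ge0$, then \eqref{eq:claim} holds for every $T$.
\end{theorem}

{\it Remark.} Kirkpatrick, Schlein and Staffilani \cite[Theorem 1.1]{KSS} proved convergence in class (I) for $0\le V\in W^{2,\infty}$ and $\beta<3/4$, and indicated how to reach $\beta<1$. They assumed bounded energy per particle, which implies \eqref{eq:reg} with $s=1$. Theorem \ref{thm:main} applies, for instance, to $\psi_N=\ph^{\otimes N}$ with any normalized $\ph\in H^s$, if $W_N$ is bounded. Negative times follow by complex conjugation.

\medskip

The range $s>0$ cannot be enlarged. Without \eqref{eq:reg}, a single particle can deplete the condensate.

\begin{theorem}\label{thm:counter}
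Let $\ph=1/(2\pi)$ be the constant orbital. There are bounded potentials $W_N$ in class {\rm(II)} with $b_0=4\pi$, normalized $\psi_N\in L^2_{\rm sym}(\Lambda^N)$, and times $t_N\to0^+$ such that
\[
\langle\ph,\gamma_N^{(1)}\ph\rangle=1-\frac1N,\qquad \langle\ph,\gamma_{N,t_N}^{(1)}\ph\rangle\le\frac12 .
\]
Thus \eqref{eq:fact} holds, and \eqref{eq:claim} fails for every $T>0$.
\end{theorem}

The proof in \cite{KSS} uses the BBGKY hierarchy, following Spohn \cite{Sp}, Erd\H os, Schlein and Yau \cite{ESY}, and Klainerman and Machedon \cite{KM}. Herr and Sohinger \cite{HS} extended it to all rectangular tori. Shen \cite{Sh} obtained the focusing equation on the torus from a three-dimensional gas. On $\bR^2$, Jeblick, Leopold and Pickl \cite{JLP} treated repulsive potentials with every $\beta>0$, and bounded potentials in the Gross--Pitaevskii scaling. They assume that $\ph_t\in H^3$ and that the energy per particle converges to the energy of $\ph$.

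Attractive potentials on $\bR^2$ were studied in \cite{CH,JP,NN}. Bo\ss mann, Dietze and Nam \cite{BDN} allow arbitrarily strong attraction for $\beta<3/2$. Reichmann \cite{Re} allows all $\beta$, and some stretched exponential scalings, under a stability condition. Both papers take $\ph\in H^4$, and all the two-dimensional results just listed assume finite energy. In one dimension, Rosenzweig \cite{Ro} obtained a result for $L^2$ condensates and a restricted class of $N$-particle data.

\medskip

Below the energy space, no conserved quantity controls the singular interaction. We construct an almost conserved one. Consider a state with at most $N^{1-\sigma}$ excitations over a coherent state. The annihilation operator in the Heisenberg picture solves an operator valued Hartree equation. We expand it around the classical solution, and estimate the terms with the operators kept in their given order. A lattice point count shows that each order costs an arbitrarily small power of $N$, while it gains $N^{-\sigma/2}$. Stopping at order $N^{1/3}$ gives an observable which is close to the number of excitations and is conserved up to stretched exponentially small errors. These errors are small enough to be summed over a coherent state decomposition of any $\psi_N$ satisfying \eqref{eq:reg} and \eqref{eq:fact}. Class (II) is reduced to soft potentials by a comparison of resolvents.

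Several ingredients come from earlier work. The fluctuation dynamics is that of Hepp \cite{He}, Ginibre and Velo \cite{GV}, and Rodnianski and Schlein \cite{RS}. Expansions of Heisenberg observables, with dispersive bounds on the terms, appear in \cite{FKS}. The function spaces and the lattice point count come from \cite{B}; for their use with hierarchies see \cite{KSS,CH2}. Treating finitely many modes classically follows \cite{LSY,LNR}. Almost conserved quantities built from long expansions are familiar from Nekhoroshev theory and from \cite{ADHH}, and our exponential weights are of Combes--Thomas type \cite{CT}. The replacement of a hard potential by a soft one goes back to Dyson; see \cite{LY,JLP} for two dimensions.

\medskip

Some cases are not settled here. The example in Theorem \ref{thm:counter} belongs to class (II), and we do not decide the endpoint $s=0$ within class (I); a partial result is given at the end of Section \ref{sec:proof}. The lattice point count does not apply to irrational tori. The coherent state decomposition uses the compactness of $\Lambda$, so we make no claim about $\bR^2$.

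\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We work in the bosonic Fock space $\cF$ over $L^2(\Lambda)$, with vacuum $\Omega$, annihilation operators $a_x$ and number operator $\cN$. We write $P_m=\one(\cN\le m)$. An operator has {\it width} $n$ if it changes the number of particles by at most $n$. The Weyl operators are normalized by
\[
\cW(u)=\exp\big(\sqrt N(a^*(u)-a(u))\big),\qquad \cW(u)^*a_x\cW(u)=a_x+\sqrt N\,u(x).
\]
Constants $C$ do not depend on $N$, and $N$ is always assumed to be large.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fatou's lemma gives $\ph\in H^s$. We may assume that $s\le1$. Fix $T<T_*$. There are five steps.

\medskip

{\it Step 1. Reduction to soft potentials.} In class (II), Proposition \ref{prop:soft} replaces $W_N$ by a potential of polynomially small range. This changes $\psi_{N,t}$ by $o(1)$ in norm, uniformly on $[0,T]$. In both classes we may therefore assume that $W_N=V_N/N$, where $V_N$ is real and even and, for some fixed $\beta>0$,
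\begin{equation}\label{eq:soft}
|V_N(x)|\le C\lambda^2\,\one(|x|\le C/\lambda),\qquad \lambda=N^\beta,\qquad \int V_N\to b_0 .
\end{equation}
Then $H_N$ is the restriction to the $N$-particle sector of
\[
\cH_N=\cK+\frac1{2N}\int V_N(x-y)\,a_x^*a_y^*a_ya_x\,\rd x\,\rd y,\qquad \cK=\rd\Gamma(-\Delta).
\]

\medskip

{\it Step 2. Decomposition of the initial wave function.} Let $\Pi$ be the projection onto the momenta $|p|\le K=N^{1/8}$. Its rank is $D\le CN^{1/4}$. Factor $\cF=\cF_<\otimes\cF_>$ according to $\Pi$ and $1-\Pi$. For $u\in\operatorname{Ran}\Pi\simeq\bC^D$ put $\Omega_u=\cW(u)\Omega\in\cF_<$. Then
\[
\int|\Omega_u\rangle\langle\Omega_u|\,\rd\mu(u)=1,\qquad \rd\mu(u)=(N/\pi)^D\,\rd u .
\]
Let $\xi_u=\langle\Omega_u,\psi_N\rangle\in\cF_>$ be the partial inner product. It has norm at most one, and $\rd\nu=\|\xi_u\|^2\rd\mu$ is a probability measure. The moments of $\nu$ are anti-normally ordered expectations in $\psi_N$. For a one-particle operator $O$ this gives
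\[
\int\langle u,Ou\rangle\,\rd\nu=\tr\,\Pi O\Pi\big(\gamma_N^{(1)}+N^{-1}\big),\qquad \int\|u\|^4\,\rd\nu\le\Big(1+\frac{D+1}N\Big)^2 .
\]
The choice $O=(1-\Delta)^s$ yields $\int\|u\|_{H^s}^2\rd\nu\le C$. The choices $O=1$ and $O=1-|\ph\rangle\langle\ph|$, with the bound on the fourth moment, show that $\|u\|\to1$ and $\|u-\langle\ph,u\rangle\ph\|\to0$ in probability. By interpolation there are $\eta_N\to0$ such that
\[
\cS_N=\Big\{u\in\operatorname{Ran}\Pi:\ \min_\vartheta\|u-e^{i\vartheta}\ph\|_{H^{s/2}}\le\eta_N\Big\}
\]
satisfies $\nu(\cS_N)\to1$. Put $M=\lfloor NK^{-s}\rfloor$ and
\begin{equation}\label{eq:decomp}
\psi_N'=\int_{\cS_N}\cW(u)\big(\Omega\otimes P_M\xi_u\big)\,\rd\mu(u).
\end{equation}
Thus $\psi_N'=(Q\otimes P_M)\psi_N$, where $Q=\int_{\cS_N}|\Omega_u\rangle\langle\Omega_u|\rd\mu$. Since $0\le Q\le1$, we have $\|(1-Q)\psi_N\|^2\le1-\nu(\cS_N)$. By \eqref{eq:reg}, the expected number of particles in $\cF_>$ is at most $CNK^{-2s}=o(M)$. Finally, $\cS_N$ lies in the ball of radius 2. Hence
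\begin{equation}\label{eq:volume}
\|\psi_N-\psi_N'\|\to0,\qquad \mu(\cS_N)\le(4N)^D\le e^{CN^{1/4}\log N}.
\end{equation}

\medskip

{\it Step 3. The classical evolution.} For $u\in\cS_N$ let $u_t$ solve the Hartree equation
\begin{equation}\label{eq:hartree}
i\partial_tu_t=-\Delta u_t+(V_N*|u_t|^2)u_t,\qquad u_0=u .
\end{equation}
Put $q_t=1-|\ph_t\rangle\langle\ph_t|$. We apply Proposition \ref{prop:hartree}, with $s/2$ in place of $s$, to arbitrary sequences chosen from the sets $\cS_N$ and multiplied by suitable phases. It gives
\begin{equation}\label{eq:close}
\sup_{u\in\cS_N}\ \sup_{0\le t\le T}\|q_tu_t\|\to0 .
\end{equation}
It also shows that these solutions are bounded in the Bourgain space $X^{s/2,b}$ on $[0,T]$, uniformly in $N$ and $u\in\cS_N$, for every $b>1/2$ close enough to $1/2$.

\medskip

{\it Step 4. The fluctuations.} Define
\begin{equation}\label{eq:fluct}
\cU(t,t')=\cW(u_t)^*e^{-i(t-t')\cH_N}\cW(u_{t'}).
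\end{equation}
By Step 3 we may apply Theorem \ref{thm:number} with $\sigma=s/8$. It gives an integer $M'$, with $M\le M'\le CM$, such that
\begin{equation}\label{eq:tail}
\|(1-P_{M'})\,\cU(t,0)P_M\|\le Ce^{-N^{1/3}/5}\qquad\text{for all }u\in\cS_N,\ t\in[0,T].
\end{equation}

\medskip

{\it Step 5. Conclusion.} The operator $\cZ=\cW(u_t)^*\rd\Gamma(q_t)\cW(u_t)$ has width 1. By \eqref{eq:close},
\[
\|\cZ P_{2M'}\|\le\big(\sqrt{2M'+1}+\sqrt N\|q_tu_t\|\big)^2=o(N).
\]
For fixed $\eta>0$ it follows that
\[
\|\one(\rd\Gamma(q_t)>\eta N)\,\cW(u_t)P_{M'}\|\le(\eta N)^{-M'}\|\cZ^{M'}P_{M'}\|\le e^{-M'} .
\]
We insert this bound and \eqref{eq:tail} into \eqref{eq:decomp}. By \eqref{eq:volume},
\[
\sup_{0\le t\le T}\|\one(\rd\Gamma(q_t)>\eta N)\psi_{N,t}\|\le\|\psi_N-\psi_N'\|+C\mu(\cS_N)e^{-N^{1/3}/5}\to0 .
\]
Since $\rd\Gamma(q_t)\le N$ on the $N$-particle sector and $\eta$ is arbitrary, $\tr q_t\gamma_{N,t}^{(1)}\to0$ uniformly on $[0,T]$. The standard inequality
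\[
\tr\,\big|\gamma_{N,t}^{(k)}-|\ph_t\rangle\langle\ph_t|^{\otimes k}\big|\le2\big(k\tr q_t\gamma_{N,t}^{(1)}\big)^{1/2}
\]
now gives \eqref{eq:claim}.
\end{proof}

{\it Remark.} In class (I), the hypothesis \eqref{eq:reg} can be dropped if $\ph\in H^s$ and the trace norm in \eqref{eq:fact} is $O(N^{-2\sigma})$ for some $0<\sigma<1/4$. Indeed, one then takes $\Pi=|\ph\rangle\langle\ph|$ and $M=\lfloor N^{1-\sigma}\rfloor$ in Step 2. The excited particles may have arbitrary momenta in this case.

\section{Space-Time Estimates}\label{sec:st}

In this section and the next two, $V_N$ satisfies \eqref{eq:soft} and $s\in(0,1]$ is arbitrary. We fix $0<\eps<s/8$ and put
\[
b=\tfrac12+\eps,\qquad b'=\tfrac12-2\eps,\qquad \Theta=\lambda^{14\eps}.
\]
Constants may depend on $s$, $\eps$ and $\beta$. The Bourgain norms are
\[
\|f\|_{X^{s,b}}=\|e^{-it\Delta}f\|_{H^b(\bR;H^s)},\qquad X^b=X^{0,b}.
\]
We use the same notation for functions with values in a Hilbert space, and for functions on $\Lambda^2$, where $\Delta=\Delta_x+\Delta_y$.

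Let $I$ be an interval of length $\tau\le1$, and let $\chi_I$ be a fixed bump function, rescaled so that it equals 1 on $I$. For $t\in I$ put
\[
(\cG f)(r)=-i\chi_I(r)\int_t^re^{i(r-r')\Delta}f(r')\,\rd r' .
\]
Since $1-b-b'=\eps$, the standard linear estimate \cite[Lemma 2.1]{GTV} reads
\begin{equation}\label{eq:duhamel}
\|\cG f\|_{X^{s,b}}\le C\tau^\eps\|f\|_{X^{s,-b'}} .
\end{equation}
It holds also for $s=0$ and for Hilbert space valued functions.

\begin{lemma}\label{lm:collapse}
Every Hilbert space valued function $f(t,x,y)$ satisfies
\begin{equation}\label{eq:collV}
\big\||V_N(x-y)|^{1/2}f\big\|_{L^2(\bR\times\Lambda^2)}\le C\lambda^{7\eps}\|f\|_{X^{b'}} .
\end{equation}
If the momentum of $f$ in the variable $x$ is at most $K\ge1$, then
\begin{equation}\label{eq:collK}
\|f(t,x,x)\|_{L^2(\bR\times\Lambda)}\le CK^{7\eps}\|f\|_{X^{b'}} .
\end{equation}
\end{lemma}

\begin{proof}
Let $P\in\bZ^2$. A disc of radius $K\ge1$ contains at most $CK^\eps$ lattice points $p$ of the circle $|2p-P|^2=n$. Indeed, if it contains three, they span a triangle with area at least $1/2$ and sides at most $2K$. Its circumradius is at most $4K^3$, so $n\le CK^6$. The divisor bound shows that $n$ has at most $Cn^{\eps/6}$ representations as a sum of two squares.

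First let $f=e^{it\Delta}f_0$, and integrate over a time interval of length $2\pi$. On the left sides of \eqref{eq:collV} and \eqref{eq:collK}, components with different total momenta or different energies are orthogonal. A single component has the form $e^{iP\cdot y}g(x-y)$, with $\hat g$ supported on a circle as above. In the situation of \eqref{eq:collK}, the Schwarz inequality gives $\|g(0)\|^2\le CK^\eps\|g\|_2^2$. For \eqref{eq:collV}, we bound $|V_N|$ by a multiple of a Fej\'er kernel. This majorant has bounded Fourier coefficients, supported in $|p|\le C\lambda$. Schur's test then gives $\int|V_N|\|g\|^2\le C\lambda^\eps\|g\|_2^2$.

A function in $X^b$ is an absolutely convergent superposition of modulated free waves. Moreover, $\sum_j\|\chi(t-j)f\|_{X^b}^2\le C\|f\|_{X^b}^2$ for $\chi\in C_c^\infty(\bR)$. Hence both estimates hold with $X^b$ on the right, and with constants $C\lambda^{\eps/2}$ and $CK^{\eps/2}$. With $X^0$ on the right they hold with constants $C\lambda$ and $CK$, by \eqref{eq:soft} and Bernstein's inequality. We interpolate, noting that $1-b'/b\le6\eps$.
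\end{proof}

A {\it field} is a linear map $F:\cF\to L^2(\Lambda;\cF)$, written $(F\xi)(x)=F(x)\xi$. One example is $a$, defined on vectors with finitely many particles. A function $u$ is identified with the field $\xi\mapsto u\otimes\xi$. For time dependent fields we put
\[
\tri F\tri=\sup_{\|\xi\|=1}\|F\xi\|_{X^b}.
\]
Since $b>1/2$, we have $\sup_t\|F(t)\|\le C\tri F\tri$.

\begin{lemma}\label{lm:mult}
For every $\cF$-valued function $f(t,x)$,
\[
\|F(t,y)f(t,x)\|_{X^{b'}}\le C\tri F\tri\,\|f\|_{X^{b'}} .
\]
\end{lemma}

\begin{proof}
Replace $F$ by $e^{-it\Delta_y}F$ and $f$ by $e^{-it\Delta_x}f$. The norms become Sobolev norms in time. The norm $\tri F\tri$ is that of an operator between Hilbert spaces, so it does not change when we tensor with the identity in $x$. By interpolation it suffices to show that $f\mapsto Ff$ is bounded on $L^2$ and on $H^b$. The first bound is clear.

For the second, we use the seminorm $\big(\iint\|g(t+h)-g(t)\|^2|h|^{-1-2b}\rd t\,\rd h\big)^{1/2}$. The increment of $Ff$ is
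\[
F(t+h)\big(f(t+h)-f(t)\big)+\big(F(t+h)-F(t)\big)f(t).
\]
The first term contributes at most $C\sup_t\|F(t)\|\,\|f\|_{H^b}$. In the second we write $f(t)=\int e^{it\omega}\hat f(\omega)\rd\omega$. By Minkowski's inequality it contributes at most $C\tri F\tri\int\|\hat f(\omega)\|\rd\omega\le C\tri F\tri\,\|f\|_{H^b}$.
\end{proof}

For three fields we define
\begin{equation}\label{eq:T}
\cT(F_1,F_2,F_3)(x)=\int V_N(x-y)\,F_1(y)^*F_2(y)F_3(x)\,\rd y .
\end{equation}
This means that we apply $F_3$, then $F_2$, multiply by $V_N(x-y)$, and apply the adjoint of $F_1$ in the variable $y$. For bounded fields the result is a field of norm at most $\|V_N\|_\infty\prod_j\|F_j\|$.

\begin{proposition}\label{prop:tri}
We have $\tri\cG\cT(F_1,F_2,F_3)\tri\le C\Theta\,\tri F_1\tri\,\tri F_2\tri\,\tri F_3\tri$.
\end{proposition}

\begin{proof}
The pairing of $\cT(F_1,F_2,F_3)\xi$ with $f\in X^{b'}$ equals
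\[
\int V_N(x-y)\,\big\langle F_1(t,y)f(t,x),\,F_2(t,y)F_3(t,x)\xi\big\rangle\,\rd t\,\rd x\,\rd y .
\]
By the Schwarz inequality, \eqref{eq:collV} and Lemma \ref{lm:mult}, it is at most $C\Theta\|f\|_{X^{b'}}\|\xi\|\prod_j\tri F_j\tri$. The claim follows by duality and \eqref{eq:duhamel}.
\end{proof}

For scalar functions, regularity removes the factor $\Theta$. Summing \eqref{eq:collK} over dyadic $K$, and using Lemma \ref{lm:mult}, we recover Bourgain's estimate $\|fg\|_{L^2}\le C\|f\|_{X^{s,b}}\|g\|_{X^{b'}}$. By duality,
\begin{equation}\label{eq:scalar}
\|f_1f_2f_3\|_{X^{-b'}}\le C\|f_1\|_{X^{s,b}}\|f_2\|_{X^{s,b}}\|f_3\|_{X^b}.
\end{equation}
The same proof applies if factors on the left are conjugated or translated in space.

\begin{proposition}\label{prop:hartree}
Let $\ph\in H^s$ and $T<T_*$. Let $u^N_t$ solve \eqref{eq:hartree}, with $u^N_0\to\ph$ in $H^s$. Then $u^N_t\to\ph_t$ in $H^s$, uniformly on $[0,T]$. Moreover, the restrictions of $u^N$ to $[0,T]$ have extensions that are bounded in $X^{s,b}$ for large $N$.
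\end{proposition}

\begin{proof}
The norms depend only on the modulus of the space-time Fourier transform. In \eqref{eq:scalar} we may therefore move $s$ derivatives onto the factor with the highest momentum. Since $\|V_N\|_1\le C$, this gives
\[
\|\cT(f_1,f_2,f_3)\|_{X^{s,-b'}}+\|\bar f_1f_2f_3\|_{X^{s,-b'}}\le C\prod_j\|f_j\|_{X^{s,b}} .
\]
By \eqref{eq:duhamel}, both \eqref{eq:nls} and \eqref{eq:hartree} are solved by contraction in a fixed ball of $X^{s,b}$, on intervals whose length depends only on the $H^s$ norm of the data. Translations are strongly continuous on $X^{s,b}$. Hence \eqref{eq:soft} implies $\cT(f,f,f)\to b_0|f|^2f$ in $X^{s,-b'}$ for every fixed $f\in X^{s,b}$. Subtracting the two fixed point equations, we obtain convergence in $X^{s,b}$ on the first interval. Since $\|\ph_t\|_{H^s}$ is bounded on $[0,T]$, finitely many repetitions finish the proof.
\end{proof}

\section{Expansion of the Heisenberg Field}\label{sec:exp}

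Let $u$ solve \eqref{eq:hartree} on $[0,T]$, and let it be extended so that $\|u\|_{X^{s,b}}\le R$. Constants may now depend on $R$. Up to a scalar, which only affects a phase, the generator of \eqref{eq:fluct} is $\cK+\cL(t)$, where $\cL=\cL_2+\cL_3+\cL_4$ and
\begin{align*}
\cL_2&=\int V_N(x-y)\Big(|u_t(y)|^2a_x^*a_x+u_t(x)\bar u_t(y)a_x^*a_y+\tfrac12\big(u_t(x)u_t(y)a_x^*a_y^*+{\rm h.c.}\big)\Big)\rd x\,\rd y,\\
\cL_3&=N^{-1/2}\int V_N(x-y)\,a_x^*\big(u_t(y)a_y^*+\bar u_t(y)a_y\big)a_x\,\rd x\,\rd y,\qquad \cL_4=\cH_N-\cK ;
\end{align*}
see \cite{GV,RS}. We need this only in Duhamel form, after multiplication from the left by some $P_m$. In that form it extends from smooth $u$ to $L^2$ solutions by continuity. The operators $\cL_j$ have width 2, and
\begin{equation}\label{eq:crude}
\|\cL_j(t)P_N\|\le N^C .
\end{equation}

Let $g$ be a formal real parameter, and put $\cL^g=\cL_2+g\cL_3+g^2\cL_4$ and $Z=N^{-1/2}a$. The commutation relations give
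\begin{equation}\label{eq:comm}
[gZ,\cK+\cL^g]=-\Delta(gZ)+\cT(u+gZ,u+gZ,u+gZ)-\cT(u,u,u).
\end{equation}
Fix $I=[t_0,t_0+\tau]\subset[0,T]$ and $t\in I$. We define a formal series $F(r;t)=\sum_{n\ge0}g^nB_n(r;t)$, with $B_0=u_r$, by
\begin{equation}\label{eq:heis}
i\partial_rF=-\Delta F+\cT(F,F,F),\qquad F(t;t)=u_t+gZ .
\end{equation}
To write this order by order, put
\[
\cA_1B=\cG\cT(u,u,B)+\cG\cT(u,B,u),\qquad \cA_2B=\cG\cT(B,u,u).
\]
Let $\chi$ be a bump function of unit scale that equals 1 on $I$. For $r\in I$, equation \eqref{eq:heis} says that
\begin{equation}\label{eq:rec}
B_n=Y_n+(\cA_1+\cA_2)B_n\qquad(n\ge1),
\end{equation}
where
\[
Y_1=\chi(r)e^{i(r-t)\Delta}Z,\qquad Y_n=\sum_{\substack{n_1+n_2+n_3=n\\ n_1,n_2,n_3<n}}\cG\cT(B_{n_1},B_{n_2},B_{n_3})\quad(n\ge2).
\]
We use \eqref{eq:rec} to define $B_n$ for all $r\in\bR$. The maps $\cA_j$ preserve widths and commute with the compressions $B\mapsto P_mBP_m$. The next lemma therefore solves \eqref{eq:rec} on vectors with finitely many particles, and $B_n$ has width $n$.

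The map $\cA_2$ takes an adjoint, and Proposition \ref{prop:tri} bounds it only with the large factor $\Theta$. The point of the lemma is that this factor has to be paid just once.

\begin{lemma}\label{lm:lin}
Consider a product of $j$ factors $\cA_1$ or $\cA_2$, acting on fields with the norm $\tri\cdot\tri$. Put $\delta=C\tau^\eps$. The norm of the product is at most $\delta^j$ if $\cA_2$ occurs an even number of times, and at most $C\Theta\delta^{j-1}$ otherwise. If $\delta\le1/4$, then $1-\cA_1-\cA_2$ has an inverse of norm at most $C\Theta$.
\end{lemma}

\begin{proof}
On scalar functions in $X^b$, both maps have norm at most $\delta$, by \eqref{eq:duhamel} and \eqref{eq:scalar}. For a field $B$ and $\xi,\xi'\in\cF$,
\[
\langle\xi',(\cA_1B)\xi\rangle=\cA_1\langle\xi',B\xi\rangle,\qquad \langle\xi',(\cA_2B)\xi\rangle=\cA_2\langle\xi,B\xi'\rangle .
\]
An even product $\cA$ thus satisfies $\langle\xi',(\cA B)\xi\rangle=\cA\langle\xi',B\xi\rangle$. Summing the squared norms over an orthonormal basis of vectors $\xi'$ proves the first bound. An odd product has the form $\cA_1^k\cA_2\cA$ with $\cA$ even, and we use Proposition \ref{prop:tri} for the middle factor. There are $2^j$ products of length $j$, so the Neumann series converges.
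\end{proof}

\begin{proposition}\label{prop:coef}
Let $\delta\le1/4$ and let $\rho\ge1$ be an integer. For $r,t\in I$ and $1\le n\le\rho$,
\begin{align}
\|P_{2\rho-n}B_n(r;t)P_{2\rho-n}\|&\le\big(C\Theta^3\sqrt{\rho/N}\big)^n,\label{eq:Bn}\\
\big\|\big(B_1(r;t)-e^{i(r-t)\Delta}Z\big)P_\rho\big\|&\le CN^{-1/2}\big(\delta\sqrt\rho+\Theta\big).\label{eq:B1}
\end{align}
\end{proposition}

\begin{proof}
Put $y_n=\tri P_{2\rho-n}B_nP_{2\rho-n}\tri$. Then $y_0\le R$, and Lemma \ref{lm:lin} gives $y_1\le z:=C\Theta\sqrt{\rho/N}$. In a term of $P_{2\rho-n}Y_nP_{2\rho-n}$, the two factors other than $B_{n_j}$ have total width $n-n_j$. Hence $B_{n_j}$ may be compressed by $P_{2\rho-n_j}$. Proposition \ref{prop:tri} and Lemma \ref{lm:lin} give
\[
y_n\le C\Theta^2\sum_{\substack{n_1+n_2+n_3=n\\ n_1,n_2,n_3<n}}y_{n_1}y_{n_2}y_{n_3}\qquad(n\ge2).
\]
Each term has at least two nonzero indices. Since $\sum_{0<j<n}j^{-2}(n-j)^{-2}\le Cn^{-2}$, induction yields $y_n\le z(C_1\Theta^2z)^{n-1}n^{-2}$ for a large constant $C_1$. This proves \eqref{eq:Bn}.

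For \eqref{eq:B1}, expand $B_1-Y_1$ in the Neumann series. The even products contribute at most $C\delta\sqrt{\rho/N}$. The sum of the odd products, evaluated at time $r$, has the form $N^{-1/2}\int k(x,y)a_y^*\,\rd y$. The scalar bounds on $\cA_1,\cA_2$ show that the operator $k$ has norm at most $C\delta$. Applying the field to the vacuum, and using Lemma \ref{lm:lin} with the compression by $P_1$, we get $\|k\|_{\rm HS}\le C\Theta$. By the commutation relations,
\[
\int\Big\|\int k(x,y)a_y^*\xi\,\rd y\Big\|^2\rd x\le\|k\|_{\rm HS}^2\|\xi\|^2+\|k\|^2\langle\xi,\cN\xi\rangle .
\]
This proves \eqref{eq:B1}.
\end{proof}

As a function of the initial time $t$, the series satisfies a linear equation. Put
\[
\cD^g=\partial_t+i[\cK+\cL^g(t),\,\cdot\,].
\]
Expressions involving $\cK$ and $\Delta$ are understood in the interaction picture, that is, for $e^{it\cK}e^{-ir\Delta}F(r;t)e^{-it\cK}$. In this picture each $P_mB_nP_m$ is a norm convergent series of iterated integrals over $[t,r]$. The integrands are bounded operators, strongly continuous together with their adjoints. This justifies the differentiations below.

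\begin{lemma}\label{lm:cons}
For $r,t\in I$ we have $\cD^gF(r;t)=0$ as a formal series in $g$.
\end{lemma}

\begin{proof}
The operation $\cD^g$ is a derivation. It commutes with adjoints, with $\partial_r$ and with $\Delta$. So $Y=\cD^gF$ solves the linearization of \eqref{eq:heis} around $F$. Differentiating the initial condition in \eqref{eq:heis}, and using \eqref{eq:hartree}, we find
\[
\partial_tF\big|_{r=t}=i\big(-\Delta(gZ)+\cT(F,F,F)-\cT(u,u,u)\big)\big|_{r=t}.
\]
By \eqref{eq:comm}, $Y$ vanishes at $r=t$. If $Y\neq0$, its lowest nonzero coefficient $y$ solves
\[
i\partial_ry=-\Delta y+\cT(y,u,u)+\cT(u,y,u)+\cT(u,u,y)
\]
with zero data. Since $V_N$ is bounded, Gronwall's inequality gives $P_myP_m=0$ for every $m$, a contradiction.
\end{proof}

\section{A-Priori Bounds on the Number of Excitations}\label{sec:number}

\begin{theorem}\label{thm:number}
Let $0<\sigma<1/4$ and suppose that $\eps\le\sigma/(300\beta)$. Let $u$ solve \eqref{eq:hartree} on $[0,T]$, with $\|u\|_{X^{s,b}}\le R$. Then, for large $N$, all integers $M\in[N^{3/4},N^{1-\sigma}]$ and all $t\in[0,T]$,
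\[
\|(1-P_{CM})\,\cU(t,0)P_M\|\le Ce^{-N^{1/3}/5}.
\]
The constant $C$ and the lower bound on $N$ depend on $u$ only through $R$ and $T$.
\end{theorem}

\begin{proof}
We show that there is $\tau>0$, independent of $N$, such that
\begin{equation}\label{eq:step}
\|(1-P_{2M})\,\cU(t,t_0)P_M\|\le e^{-N^{1/3}/5}\qquad\text{for }t\in I=[t_0,t_0+\tau],
\end{equation}
whenever $N^{3/4}\le M=O(N^{1-\sigma})$. A bounded number of iterations then proves the theorem. Put
\[
\rho=4M,\qquad \kappa=N^{1/3},\qquad n_0=\lceil\kappa\rceil,\qquad \theta=\kappa/\rho .
\]

\medskip

{\it Step 1. An almost conserved observable.} Define the symmetric operators
\[
\cO_n(t)=N\sum_{\substack{n_1+n_2=n+2\\ n_1,n_2\ge1}}B_{n_1}(t_0;t)^*B_{n_2}(t_0;t),\qquad \cO(t)=\sum_{n=0}^{n_0}\cO_n(t).
\]
Then $\cO(t_0)=\cN$, and $\cO(t)$ has width $n_0+2$. The $\cO_n$ are the coefficients of $Ng^{-2}(F-u_{t_0})^*(F-u_{t_0})$, which is annihilated by $\cD^g$ according to Lemma \ref{lm:cons}. Let $\cD$ be $\cD^g$ at $g=1$. In $\cD\cO$ all terms cancel except those at the end of the sum:
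\begin{equation}\label{eq:DO}
\cD\cO=i[\cL_3,\cO_{n_0}]+i[\cL_4,\cO_{n_0}+\cO_{n_0-1}].
\end{equation}
By \eqref{eq:Bn}, for $n\le n_0$,
\[
\|P_{3\rho/2}\,\cO_nP_{3\rho/2}\|\le C(n+1)\,\rho\,\Theta^6\big(C\Theta^3\sqrt{\rho/N}\big)^n .
\]
The condition on $\eps$ gives $\Theta^9\sqrt{\rho/N}\to0$. For $n\ge1$ the right side is therefore $o(\rho)e^{-n}$, uniformly in $n$. By \eqref{eq:crude} and \eqref{eq:DO},
\begin{equation}\label{eq:small}
\|P_\rho(\cD\cO)P_\rho\|\le N^Ce^{-\kappa}.
\end{equation}
For $n=0$ we use \eqref{eq:B1} and $\Theta=o(\sqrt\rho)$, which give $\|P_\rho(\cO_0-\cN)P_\rho\|\le(C\delta+o(1))\rho$. We fix $\tau$ so small that $\delta\le1/4$ and that
\[
E(t)=P_\rho\big(\cO(t)-\cN\big)P_\rho\qquad\text{satisfies}\qquad\|E(t)\|\le\rho/100 .
\]

\medskip

{\it Step 2. Truncation.} Put $\cM=\min(\cN,\rho)$, $\widetilde\cO=\cM+E$ and $\cR=\cD\widetilde\cO$. Then
\[
\cR=P_\rho\big(\cD\cO-i[\cL,\cO]\big)P_\rho+i[\cL,\widetilde\cO-\rho].
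\]
Since $\widetilde\cO-\rho=P_\rho(\widetilde\cO-\rho)P_\rho$, the operator $\cR$ is self-adjoint and $\|\cR\|\le N^C$. Let $P'=P_{0.9\rho}$. All operators involved have width $O(n_0)=o(\rho)$, so $\cR P'=P_\rho(\cD\cO)P'$. By \eqref{eq:small},
\[
\|\cR-(1-P')\cR(1-P')\|\le N^Ce^{-\kappa}.
\]
Consequently
\begin{equation}\label{eq:Rw}
\|e^{-z\cM}\,\cR\,e^{-(\theta-z)\cM}\|\le N^Ce^{-0.9\kappa}\qquad(0\le z\le\theta).
\end{equation}

\medskip

{\it Step 3. Exponential weights.} The function $z\mapsto e^{z\cM}Ee^{-z\cM}$ is a Laurent polynomial of degree at most $n_0+2$ in $e^z$. Its norm equals $\|E\|$ for imaginary $z$. By the maximum principle, its norm for $0\le z\le\theta$ is at most $e^{\theta(n_0+2)}\|E\|$. Since $\theta n_0\le CN^{2/3-3/4}$, this is at most $\rho/50$. Gronwall's inequality in $z$ gives
\begin{equation}\label{eq:weights}
\|e^{z\cM}e^{-z\widetilde\cO}\|=\|e^{-z\widetilde\cO}e^{z\cM}\|\le e^{z\rho/50}\qquad(0\le z\le\theta).
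\end{equation}
Let $w(t)=e^{-\theta\widetilde\cO(t)}$. Duhamel's formula reads
\[
\cD w=-\int_0^\theta e^{-z\widetilde\cO}\,\cR\,e^{-(\theta-z)\widetilde\cO}\,\rd z .
\]
By \eqref{eq:Rw} and \eqref{eq:weights}, $\|\cD w\|\le N^Ce^{-0.88\kappa}$. The operator $w-e^{-\kappa}$ lives on the range of $P_\rho$. We may therefore differentiate $\cU^*w\,\cU$, where $\cU=\cU(t,t_0)$, and its derivative is $\cU^*(\cD w)\,\cU$. Since $w(t_0)=e^{-\theta\cM}$, we obtain
\[
\|w(t)\,\cU-\cU e^{-\theta\cM}\|\le N^Ce^{-0.88\kappa}.
\]
Multiply on the right by $e^{\theta\cM}P_M$, which has norm $e^{\kappa/4}$, and on the left by $1-P_{2M}$. By \eqref{eq:weights}, $\|(1-P_{2M})w(t)\|\le e^{-0.48\kappa}$. Hence
\[
\|(1-P_{2M})\,\cU P_M\|\le e^{-0.23\kappa}+N^Ce^{-0.63\kappa},
\]
which implies \eqref{eq:step}.
\end{proof}

\section{Reduction to Soft Potentials}\label{sec:soft}

\begin{proposition}\label{prop:soft}
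Let $W_N$ belong to class {\rm(II)}, and let $\psi_N$ satisfy \eqref{eq:reg}. Put $\beta=200+80/s$. There are potentials $V_N\ge0$ satisfying \eqref{eq:soft} such that the Hamiltonian $H_N'$ with interaction $V_N/N$ obeys
\[
\sup_{|t|\le T}\|e^{-itH_N}\psi_N-e^{-itH_N'}\psi_N\|\to0\qquad\text{for every }T .
\]
\end{proposition}

We first compare two-particle problems, and then change the interaction of one pair at a time. In the two lemmas below, $W,W'\ge0$ are bounded radial potentials with the same positive scattering length. Both are supported in $|x|\le\ell$, where $\ell$ is small. The constants are absolute. We use the pointwise bound
\begin{equation}\label{eq:dom}
|(-\Delta+U+1)^{-1}g|\le(-\Delta+1)^{-1}|g|\qquad(U\ge0),
\end{equation}
which follows from the Trotter formula.

\begin{lemma}\label{lm:two}
Let $h=-2\Delta+W$ and $h'=-2\Delta+W'$ on $L^2(\bR^2)$. For $\phi,\phi'\in H^2(\bR^2)$,
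\[
|\langle\phi',(W'-W)\phi\rangle|\le C\ell^{1/2}\|(h+1)\phi\|\,\|(h'+1)\phi'\| .
\]
\end{lemma}

\begin{proof}
Normalize the two norms on the right to one. Then $\|h\phi\|\le1$ and $\|\nabla\phi\|\le1$. By \eqref{eq:dom} and the Sobolev inequality, $\|\phi\|_\infty\le C$. The same bounds hold for $\phi'$ and $h'$. Let $\chi$ be a radial cutoff, equal to 1 for $r=|x|\le\ell$ and to 0 for $r\ge2\ell$, with $|\nabla\chi|\le C/\ell$. Integration by parts gives
\begin{equation}\label{eq:wronski}
\langle\phi',(W'-W)\phi\rangle=\langle h'\phi',\chi\phi\rangle-\langle\chi\phi',h\phi\rangle+2\int\nabla\chi\cdot\big(\overline{\phi'}\,\nabla\phi-\phi\,\nabla\overline{\phi'}\big).
\end{equation}
The first two terms are $O(\ell)$. By rotation invariance, we may assume either that both functions are radial, or that both have mean zero on every circle around the origin.

Suppose they are radial. Let $f>0$ be the regular radial solution of $hf=0$; it is nondecreasing. Green's formula gives
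\[
4\pi r\,|f\partial_r\phi-\phi\,\partial_rf|=\Big|\int_{|x|\le r}f\,h\phi\Big|\le\sqrt\pi\,rf(r).
\]
Thus $\partial_r\phi=\phi\,\partial_rf/f+O(1)$. For $r\ge\ell$ the ratio $\partial_rf/f$ depends only on the scattering length, so the same relation holds for $\phi'$. The last bracket in \eqref{eq:wronski} is then bounded, and the integral is $O(\ell)$.

Suppose they have mean zero. On each circle the angular derivative gives $\int|\nabla\phi|^2\ge r^{-2}\int|\phi|^2$. Since $\Delta r^{-1}=r^{-3}$ and $W\ge0$,
\[
1\ge\|\phi/r\|\,\|h\phi\|\ge\operatorname{Re}\langle\phi/r,h\phi\rangle\ge2\int\frac{|\nabla\phi|^2}r-\int\frac{|\phi|^2}{r^3}\ge\int\frac{|\phi|^2}{r^3}.
\]
There is no boundary term at the origin, because $\phi\in H^2$ implies $\phi=O(r^{3/4})$. Hence $\|\phi\|_{L^2(r\le2\ell)}\le C\ell^{3/2}$, and likewise for $\phi'$. The integral in \eqref{eq:wronski} is $O(\ell^{1/2})$.
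\end{proof}

\begin{lemma}\label{lm:res}
The Hamiltonians $H,H'$ of the form \eqref{eq:ham} with interactions $W,W'$ satisfy
\[
\|(H+1)^{-1}-(H'+1)^{-1}\|\le CN^6\ell^{1/18}.
\]
\end{lemma}

\begin{proof}
We work on all of $L^2(\Lambda^N)$. It suffices to prove the bound $CN^4\ell^{1/18}$ for two operators $H,H'$ that differ only in the pair $\{1,2\}$, while every other pair interacts through $W$ or $W'$. Let $\psi=(H+1)^{-1}g$ and $\psi'=(H'+1)^{-1}g'$ with unit vectors $g,g'$. Both functions have $H^1$ norm at most one. We have to estimate $\langle\psi',(W'-W)(x_1-x_2)\psi\rangle$.

Put $L=\ell^{1/9}$. Let $0\le\chi_L\le1$ be a smooth cutoff at scale $L$, equal to 1 for $|x|\le L$ and to 0 for $|x|\ge2L$. Define
\[
\zeta=\chi_L(x_1-x_2)\prod_{j\ge3}\big(1-\chi_L(x_1-x_j)\big)\big(1-\chi_L(x_2-x_j)\big),\qquad \omega=\chi_L(x_1-x_2)^2-\zeta^2 .
\]
Then $\zeta^2+\omega=1$ when $|x_1-x_2|\le\ell$.

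On the support of $\zeta$, particles 1 and 2 do not interact with the others. In relative and center of mass coordinates for this pair, $H$ acts there as $h+H_{\rm rest}$, where $H_{\rm rest}\ge0$ commutes with $h$. Therefore
\[
\|(h+1)\zeta\psi\|\le\|(H+1)\zeta\psi\|=\|\zeta g-2\nabla\zeta\cdot\nabla\psi-(\Delta\zeta)\psi\|\le CN^2L^{-2},
\]
and similarly for $\psi'$. We apply Lemma \ref{lm:two} with the other variables fixed. It shows that $\zeta^2$ contributes at most $CN^4L^{-4}\ell^{1/2}$.

The function $\omega$ is supported in the set $\Sigma$ where $|x_1-x_2|\le2L$ and $|x_1-x_j|\le4L$ for some $j\ge3$. As in \eqref{eq:wronski}, its contribution equals
\[
\langle H'\psi',\omega\psi\rangle-\langle\omega\psi',H\psi\rangle+\int\nabla\omega\cdot\big(\overline{\psi'}\,\nabla\psi-\psi\,\nabla\overline{\psi'}\big).
\]
This is at most $CNL^{-1}(\|\one_\Sigma\psi\|+\|\one_\Sigma\psi'\|)$. By \eqref{eq:dom}, $|\psi|\le(1-\Delta)^{-1}|g|$. For each $j$ we use H\"older's inequality and the embedding $H^2(\Lambda^2)\subset L^8(\Lambda^2)$ in the variables $(x_2,x_j)$. This gives $\|\one_\Sigma\psi\|\le CN^{1/2}L^{3/2}$, and the same bound holds for $\psi'$. The total is at most $CN^4(L^{-4}\ell^{1/2}+L^{1/2})\le CN^4\ell^{1/18}$.
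\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:soft}]
Put $\ell=N^{-\beta}$, so that $\mathfrak a_N\le d_N<\ell$. The potential $W'=c\,\one(|x|\le\ell)$ has scattering length $\mathfrak a_N$ exactly when
\[
\frac{zI_0'(z)}{I_0(z)}=\frac1{\log(\ell/\mathfrak a_N)},\qquad z=\ell\sqrt{c/2},
\]
where $I_0$ is the modified Bessel function. The left side increases from 0 to $\infty$, and it equals $z^2/2+O(z^4)$ near zero. This determines $c$. Since $\log\ell/\log\mathfrak a_N\to0$, we get $\int W'=(4\pi+o(1))/|\log\mathfrak a_N|$. Thus $V_N=NW'$ satisfies \eqref{eq:soft}.

Let $G=(H_N+1)^{-1}$ and $G'=(H_N'+1)^{-1}$. We extend $G$ and $e^{-itH_N}$ by zero on the orthogonal complement of the form domain. For bounded $W_N$, Lemma \ref{lm:res} gives $\|G-G'\|\le CN^6\ell^{1/18}$. In general we apply this to $\min(W_N,n)$ and let $n\to\infty$. The resolvents converge strongly to $G$, by monotone convergence of forms \cite{Si}, and the corresponding heights $c$ converge. So the bound holds for all $W_N$.

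Differentiating $Ge^{-i(t-r)H_N}e^{-irH_N'}G'$ in $r$ gives $\|G(e^{-itH_N}-e^{-itH_N'})G'\|\le|t|\,\|G-G'\|$. Hence
\begin{equation}\label{eq:groups}
\|(e^{-itH_N}-e^{-itH_N'})(G')^2\|\le C(2+|t|)N^{6-\beta/18}.
\end{equation}
Let $\tilde\psi_N$ be the part of $\psi_N$ in which every momentum is at most $N^{1/s}$. By \eqref{eq:reg}, $\|\psi_N-\tilde\psi_N\|^2\le C/N$. Bernstein's inequality and $\|V_N\|_1\le C$ give $\langle\tilde\psi_N,H_N'\tilde\psi_N\rangle\le CN^{1+2/s}$. It follows that $\|\one(H_N'>N^{2+2/s})\psi_N\|\to0$. On the remaining spectral subspace, \eqref{eq:groups} bounds the difference of the evolutions by $C(2+T)N^{10+4/s-\beta/18}$, which tends to zero.
\end{proof}

\section{Proof of Theorem \ref{thm:counter}}

We let one fast particle travel along a long closed geodesic. It imprints a rapidly varying phase on the other particles before they have time to move.

Fix $N$. Put $d=e^{-N}$, $U(x)=\one(|x|\le d)$, $n=\lceil e^N\rceil$ and $v=(n,1)$. Then $1\le d|v|\le2$. For a large integer $k$ take
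\[
W_N=kU,\qquad \psi_N=N^{-1/2}\sum_{j=1}^Ne^{ikv\cdot x_j}\,\ph^{\otimes N}.
\]
This state has exactly one particle outside $\ph$. We have
\[
k^{-1}\big(e^{-ikv\cdot x_1}H_Ne^{ikv\cdot x_1}-k^2|v|^2\big)=-2iv\cdot\nabla_{x_1}+\sum_{i<j}U(x_i-x_j)-k^{-1}\sum_j\Delta_{x_j}.
\]
As $k\to\infty$, the last term tends to zero on smooth functions, which form a core for the remaining operator. The unitary groups therefore converge strongly.

The limiting equation is a transport equation. We evaluate its solution at time $\pi m$, with $m$ an even integer. The pairs not containing particle 1 then contribute phases in $2\pi\bZ$. So, for $t=\pi m/k$ and $k\to\infty$,
\[
e^{itk^2|v|^2}e^{-ikv\cdot x_1}e^{-itH_N}e^{ikv\cdot x_1}\ph^{\otimes N}\to\prod_{j\ge2}e^{-im\Phi(x_1-x_j)}\,\ph^{\otimes N},\qquad \Phi(x)=\int_0^\pi U(x-2rv)\,\rd r .
\]
The analogous statement holds for each term of $\psi_N$. By the Riemann--Lebesgue lemma, the fast particle and the cross terms do not contribute to the occupation of $\ph$ in the limit. Hence
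\begin{equation}\label{eq:occ}
\lim_{k\to\infty}\langle\ph,\gamma^{(1)}_{N,\pi m/k}\,\ph\rangle=\frac{N-1}N\,\Big|\frac1{|\Lambda|}\int_\Lambda e^{-im\Phi}\Big|^2 .
\end{equation}

For $x=(x^1,x^2)$ let $\vartheta\in[-\pi,\pi)$ be $x^1-nx^2$ modulo $2\pi$. This variable is uniformly distributed, and the line through $x$ in direction $v$ passes the origin at distance $|\vartheta|/|v|$. Thus
\[
\Phi(x)=|v|^{-2}\big(d^2|v|^2-\vartheta^2\big)_+^{1/2}.
\]
As $m\to\infty$, the mean of $e^{-im\Phi}$ tends to the relative measure of $\{\Phi=0\}$, which is $1-d|v|/\pi\le1-1/\pi$. Since $(1-1/\pi)^2<1/2$, we can fix an even $m$ for which \eqref{eq:occ} is less than $1/2$.

The scattering length of $kU$ tends to $d$ as $k\to\infty$. We choose $k$ so large that $\mathfrak a_N\ge d/2$, that $t_N=\pi m/k\le1/N$, and that $\langle\ph,\gamma^{(1)}_{N,t_N}\ph\rangle\le1/2$. Then $W_N$ belongs to class (II) with $b_0=4\pi$. Since $\ph_t$ is a multiple of $\ph$, the convergence \eqref{eq:claim} fails. \qed

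\end{document}
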